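\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{situation}[lemma]{Situation}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\kk}{\mathbf k}
\newcommand{\CF}{\widetilde{CF}}
\newcommand{\E}{\mathsf E}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Wh}{\operatorname{Wh}}

\title{Integral Hamiltonian Floer Theory and the Fundamental Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Starting from the integral Floer theory of Bai and Xu, we define the Hamiltonian Floer complex of any closed symplectic manifold over the Novikov ring of $\Z[\pi_1]$, and prove that it is stably isomorphic to the Morse complex of the universal cover. This strengthens the integral Arnold conjecture. If $c_1$ vanishes on $\pi_2$ and $\pi_1$ is finite with no binary polyhedral quotient, the number of nondegenerate fixed points is at least the stable Morse number.

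For every finite group $G$, we also determine up to universal constants the least number of nondegenerate fixed points on a closed symplectic manifold with fundamental group $G\times\Z^2$. As a consequence, there are nondegenerate Hamiltonian diffeomorphisms in dimension $14$ with boundedly many fixed points, although the fundamental group needs arbitrarily many generators. This answers a 1997 question of Arnold in the negative.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Arnold conjecture asks how much Morse theory survives when a function is replaced by a Hamiltonian diffeomorphism. Bai and Xu \cite{BX26} constructed the Floer complex of an arbitrary closed symplectic manifold over the integers and identified it with the Morse complex. This gives the integral Arnold conjecture, first proved in \cite{BX22} (see also \cite{Rez}). On some simply connected manifolds the resulting bound is attained and is smaller than the stable Morse number \cite{OAI2}. It does not see the fundamental group beyond its effect on integral homology.

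The purpose of this paper is to find out what the fundamental group adds. Arnold asked in 1997 whether the number of nondegenerate fixed points is at least the minimal number of generators plus relators in a presentation of $\pi_1$. Ono and Pajitnov \cite{OP} record this question together with its weak form, in which only generators are counted. They prove the weak form for weakly monotone manifolds whose fundamental group is finite and either solvable or simple. We show that the Morse inequalities over the group ring extend to all closed symplectic manifolds, in the form described below, and that even the weak form of Arnold's question has a negative answer.

Our results come in three groups:
\begin{enumerate}
\item The Floer complex over the group ring (Theorem \ref{A}).
\item Lower bounds which do not involve the Novikov ring (Theorem \ref{B}).
\item Hamiltonian diffeomorphisms with few fixed points (Theorem \ref{C}).
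\end{enumerate}

\subsection{Main result on Floer complexes}

Let $(X,\omega)$ be a closed connected symplectic manifold of dimension $2n$. Write $\pi=\pi_1(X)$ and $R=\Z[\pi]$, and define $N\ge0$ by $c_1(\pi_2(X))=N\Z$. Put
\[
\Pi=\pi_2(X)/(\ker\omega\cap\ker c_1),\qquad \Pi_0=\ker(c_1:\Pi\to\Z).
\]
Let $\Lambda$ be the graded ring whose elements of degree $-2j$ are the series $\sum a_AT^A$ with $a_A\in R$ and $c_1(A)=j$, having finitely many terms below each value of $\omega(A)$. Its degree zero part is $\Lambda_0$. Modules are right modules, except for coefficient systems. Let $C$ be the Morse complex of the universal cover, a complex of finitely generated free $R$-modules. We grade capped orbits by the Conley--Zehnder index plus $n$.

A complex is {\bf elementary} if it is freely generated by two homogeneous elements $x$ and $\partial x$. Two complexes are {\bf stably isomorphic} if they become isomorphic after finitely many elementary complexes are added to each.

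\begin{thma}[Floer complex over the group ring]\label{A}
For every nondegenerate Hamiltonian $H$ on $X$ there is a graded complex $\CF(H)$ of free $\Lambda$-modules, with one generator for each contractible $1$-periodic orbit, satisfying the following conditions.
\begin{enumerate}
\item The augmentation $R\to\Z$ takes $\CF(H)$ to the Floer complex of \cite{BX26}.
\item The PSS map lifts to a homotopy equivalence $C\otimes_R\Lambda\to\CF(H)$.
\item $\CF(H)$ is stably isomorphic to $C\otimes_R\Lambda$.
\end{enumerate}
\end{thma}

When $N>0$ the complexes are periodic, and (3) is not a formal consequence of (2): the boundaries of a contractible periodic complex are projective but need not be stably free.

\subsection{Main results on fixed points}

For a finitely generated $R$-module $M$, let $d(M)$ be its minimal number of generators, and put
\[
g(M)=\min_{s\ge0}\big(d(M\oplus R^s)-s\big),\qquad
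\bar g(M)=\Big\lceil\lim_{k\to\infty}g(M^{\oplus k})/k\Big\rceil\le g(M).
\]
The limit exists by subadditivity. Both numbers increase by one when $R$ is added to $M$. For $i\in\Z/2N$ let
\[
c_i=\sum_{j\equiv i}\operatorname{rank}C_j,\qquad M_i=\bigoplus_{j\equiv i}\coker(\partial:C_{j+1}\to C_j),
\]
and define
\[
m_i=g(M_i)+g(M_{i-1})-c_{i-1},\qquad \bar m_i=\bar g(M_i)+\bar g(M_{i-1})-c_{i-1}.
\]
These numbers do not change when an elementary complex is added to $C$, so they depend only on $X$ and $N$. Let $p_i(H)$ be the number of contractible $1$-periodic orbits of degree $i$ modulo $2N$.

\begin{thma}[Morse inequalities over the group ring]\label{B}
Let $H$ be a nondegenerate Hamiltonian on a closed connected symplectic manifold.
\begin{enumerate}
\item One always has $p_i(H)\ge\bar m_i$.
\item If $\pi$ is finite, or if $\Pi_0=0$, then $p_i(H)\ge m_i$.
\end{enumerate}
\end{thma}

The condition $\Pi_0=0$ holds for positively and for negatively monotone manifolds.

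\begin{cor}\label{betti}
For every nonzero finite-dimensional representation $\rho$ of $\pi$ over any field,
\[
p_i(H)\ge\sum_{j\equiv i}\dim H_j(X;\rho)/\dim\rho .
\]
Moreover $\bar m_i\ge b_i+\tau_i+\tau_{i-1}$, where $b_i$ is the rank of $\bigoplus_{j\equiv i}H_j(X;\Z)$ and $\tau_i$ is the minimal number of generators of its torsion. Thus Theorem \ref{B} contains the integral Arnold conjecture \cite[Corollary 1.2]{BX26}.
\end{cor}

The {\bf stable Morse number} of $X$ is the least number of critical points of a Morse function on some $X\times\mathbb R^k$ which equals a nondegenerate quadratic form on $\mathbb R^k$ outside a compact set.

\begin{cor}[Stable Morse bound]\label{stable}
Suppose that $c_1$ vanishes on $\pi_2(X)$, and that $\pi$ is finite and has no quotient which is a generalized quaternion group or a binary tetrahedral, octahedral or icosahedral group. Then a nondegenerate Hamiltonian has at least as many contractible $1$-periodic orbits as the stable Morse number of $X$.
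\end{cor}

The hypothesis on $c_1$ cannot be removed, by \cite{OAI2}.

\subsection{Main results on Arnold's question}

For a finite group $G$, let $h(G)$ be the least integer such that
\[
\dim H_1(G;\rho)+\dim H_2(G;\rho)\le h(G)\dim\rho
\]
for all primes $\ell$ and all simple $\overline\F_\ell G$-modules $\rho$.

\begin{thma}[Few fixed points]\label{C}
Let $G$ be a finite group.
\begin{enumerate}
\item On a closed connected symplectic manifold with fundamental group $G\times\Z^2$, every nondegenerate Hamiltonian diffeomorphism has at least $h(G)$ fixed points.
\item There is such a manifold of dimension $14$ with a nondegenerate Hamiltonian diffeomorphism having at most $1792\,h(G)+13344$ fixed points.
\end{enumerate}
\end{thma}

\begin{cor}[Arnold's question]\label{arnold}
There are closed connected symplectic $14$-manifolds $Y_k$ and nondegenerate Hamiltonian diffeomorphisms of $Y_k$ whose numbers of fixed points are bounded independently of $k$, while $\pi_1(Y_k)$ needs at least $\log_{120}k$ generators.
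\end{cor}

\begin{rem}
The following points remain open. We do not prove $p_i(H)\ge m_i$ when $\pi$ is infinite and $\Pi_0\ne0$. We do not remove the restriction on quotients in Corollary \ref{stable}. We do not know whether Corollary \ref{arnold} holds with finite fundamental groups.
\end{rem}

\subsection{Earlier work}

Ono and Pajitnov \cite{OP} constructed Floer complexes on covering spaces, integrally in the weakly monotone case and rationally in general, and derived lower bounds from them. The use of group ring coefficients is also discussed by Pardon \cite[\S10.7]{Par}. When both $\omega$ and $c_1$ vanish on $\pi_2$, the stable Morse bound is due to Dimitroglou Rizell--Golovko \cite{DG} and P\"oder Balkest\aa hl \cite{Pod}; this hypothesis never holds if $\pi$ is finite. Barraud \cite{Bar} bounds the number of generators of $\pi$ by a count of orbits with multiplicities, which is consistent with Corollary \ref{arnold}.

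The closest precursor of Theorem \ref{C} is the counterexample \cite{OAI1} to the Morse number bound. Like Damian \cite{Dam}, it uses the fact \cite{CGK} that direct powers of a perfect finite group need many generators while their augmentation ideals do not. It then inserts a Morse function on $X\times\mathbb R^8$ into $X\times(S^2)^4$. We take this last step from there (Lemma \ref{insert}). The examples of \cite{OAI1} have $\chi+128$ fixed points, with no control on the Euler characteristic $\chi$. The new ingredient here is a symplectic $6$-manifold whose entire stable Morse number is bounded in terms of $h(G)$.

\subsection{Structure of the paper}

Part 1 proves the lower bounds. It relies on the virtual construction of \cite{BX26}, in the form recalled in Subsection \ref{input}. Part 2 proves Theorem \ref{C}; the construction there uses no Floer theory.

\part{LOWER BOUNDS}

\section*{Outline of Part 1}

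We sort the integral counts of \cite{BX26} by homotopy classes of paths, and compare nearby Hamiltonians through the leading terms of the resulting maps. The Novikov variables are then removed algebraically. Finally we realize small complexes by Morse functions.

\section{The Floer Complex over the Group Ring---Proof of Theorem \ref{A}}

\subsection{What we use from the virtual construction}\label{input}

Fix a compatible almost complex structure. We consider the moduli spaces of Floer trajectories, of continuation cylinders, of PSS type configurations relating the Morse, pearly and Floer complexes (indicated by M, P and F), and of the families which define homotopies \cite[\S\S9--11]{BX26}. Each has one input and one output. We use the following results.

\begin{enumerate}
\item[(V1)] These moduli spaces have compatible derived orbifold charts and compatible FOP perturbations. In virtual dimension zero the perturbed isotropy-free zero locus is a finite signed set. In dimension one it is a compact oriented $1$-manifold bounded by the expected products. It is empty if the moduli space is empty \cite[\S\S8, 12, 13]{BX26}.

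\item[(V2)] The charts come from thickened moduli spaces, whose points include a map from a genus zero domain to $X$ and whose structural maps concatenate such maps. They are obtained from these by outercollaring, stabilization, changes of the compact symmetry group, and fiber products with spaces of Morse trajectories \cite[\S\S15, 17, 19--21]{BX26}.

\item[(V3)] The counts give the following relations \cite[\S13]{BX26}. Up to homotopy, continuation maps compose to continuation maps, and changes of auxiliary choices are intertwined by the maps $\Phi^{\rm FF}$ defined by constant Floer data. Moreover
\[
\Phi^{\rm PSS}\simeq\Phi^{\rm PF}\Phi^{\rm MP},\qquad
\Phi^{\rm PF}\Phi^{\rm FP}\simeq\Phi^{\rm FF},\qquad
\Phi^{\rm FP}\Phi^{\rm PF}\simeq\Phi^{\rm PP}.
\]
Each of $\Phi^{\rm FF},\Phi^{\rm PP},\Phi^{\rm MP}$ is the identity, which counts unperturbed constant solutions, plus terms of positive energy.
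\end{enumerate}

\subsection{Lifting the counts}

The base point of an orbit $x$ is $x(0)$. A critical point is its own base point.

\begin{lemma}\label{label}
Each chart carries a locally constant function with values in the homotopy classes of paths from the base point of its input to the base point of its output. The structural maps correspond to composition of paths. Constant solutions have the trivial class.
\end{lemma}

\begin{proof}
The domain of a configuration is a tree of genus zero components and intervals. The orbits at which it ends or breaks are contractible. Therefore all paths in the domain from the input to the output give the same homotopy class in $X$. No equation is used here, so the class is defined on the whole thickened moduli space. It is a continuous section of the pullback, under the map recording the two end points, of the fundamental groupoid of $X$, viewed as a covering of $X\times X$. It is invariant under the symmetry group and multiplicative under concatenation.

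Outercollaring and stabilization replace a chart by a space which deformation retracts onto it. By unique lifting of homotopies, the section and its multiplicativity extend uniquely. This also applies when evaluation maps are extended over a stabilization in the course of smoothing. A change of symmetry group has no effect. A fiber product with Morse trajectories composes the section with the classes of those trajectories. On the final chart the two end points are fixed, so the section is locally constant.
\end{proof}

Let $\CF(H)$ be generated by capped orbits together with lifts of the orbits to the universal cover, with the Novikov completion. Lift the Morse and pearly complexes in the same way. By Lemma \ref{label}, a point of a zero-dimensional perturbed zero locus takes each lift of its input to a lift of its output. There are finitely many such points for each pair of capped generators. Hence every map and homotopy in (V3) lifts to a $\Lambda$-linear one.

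The class of Lemma \ref{label} is constant on each component of a one-dimensional zero locus. So $\partial^2=0$, and all relations in (V3) continue to hold. The maps $\Phi^{\rm FF},\Phi^{\rm PP},\Phi^{\rm MP}$ are inverted by geometric series. It follows that the lifted continuation maps, $\Phi^{\rm PF}$ and $\Phi^{\rm PSS}$ are homotopy equivalences, and that the isomorphism class of $\CF(H)$ is independent of the auxiliary choices. Forgetting the lifts recovers the counts of \cite{BX26}. This proves (1) and (2) of Theorem \ref{A}.

\subsection{Leading terms}

Consider free graded $\Lambda$-modules with finite homogeneous bases. Suppose each basis element $x$ has a real weight $w(x)$, and put $w(xT^A)=w(x)-\omega(A)$. Call a linear map {\bf $\epsilon$-split} if it has the form $f_0+f_+$, where $f_0$ has entries in $R$ and preserves weights, and $f_+$ lowers weights by at least $\epsilon>0$. Then $(f'f)_0=f'_0f_0$.

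\begin{lemma}\label{leading}
Let $f:D\to D'$ be a chain map such that $f$ and both differentials are $\epsilon$-split. If $f_0$ is a homotopy equivalence of the underlying finite complexes of $R$-modules, then $D$ and $D'$ are stably isomorphic.
\end{lemma}

\begin{proof}
Let $K$ be the cone of $f$, with differential $\partial_0+\partial_+$. The cone $K_0$ of $f_0$ is contractible and is a direct sum indexed by weights. Choose a contraction $s$ which preserves weights. The map
\[
\Psi=\partial s+s\partial_0=1+\partial_+s
\]
is invertible and satisfies $\partial\Psi=\partial s\partial_0=\Psi\partial_0$. Thus $K\cong K_0\otimes_R\Lambda$. Since $K_0$ is bounded, free and contractible, it is stably isomorphic to zero, and hence so is $K$.

The mapping cylinder of $f$ contains $D$ with quotient $K$, and contains $D'$ with quotient the cone of $\mathrm{id}_D$. Both quotients are free and contractible, so both extensions split. The cone of $\mathrm{id}_D$ is a sum of elementary complexes, and the lemma follows.
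\end{proof}

\begin{prop}\label{local}\hfill
\begin{enumerate}
\item If $H^0$ has finitely many $1$-periodic orbits, then any two nondegenerate Hamiltonians sufficiently $C^\infty$-close to $H^0$ have stably isomorphic complexes.
\item If $H$ is a sufficiently small multiple of a Morse function, then $\CF(H)$ is stably isomorphic to $C\otimes_R\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Cap each contractible orbit $y$ of $H^0$. A contractible orbit $x$ of a nearby Hamiltonian is close to a unique $y$ and inherits a capping. Give $x$ the $H^0$-action of $y$ as its weight. The continuation data for the two Hamiltonians, and the families used in (V3), can be chosen close to the constant datum $H^0$ and with small total curvature. The energy of a solution then differs from its drop in weight by an error which tends to zero as the data approach $H^0$.

There is $\epsilon>0$ such that, for data close enough to $H^0$, every stable solution of energy less than $2\epsilon$ has no sphere bubbles and has all its loops close to one orbit $y$. Indeed, consider a sequence of solutions whose energies tend to zero and whose data tend to $H^0$. There is no bubbling, and after any translations a subsequence converges to a solution of zero energy. So all loops of these solutions approach the finite set of orbits of $H^0$. The loops of one solution form a connected family, which proves the claim.

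Such a solution joins two basis elements associated with the same $y$, with no power of $T$. Every other solution lowers the weight by at least $\epsilon$. By (V1), all differentials, maps and homotopies in question are $\epsilon$-split, so the relations of (V3) hold for their leading terms. The leading term of $\Phi^{\rm FF}$ is unitriangular with respect to the action, hence invertible. Therefore the leading term of a continuation map is a homotopy equivalence, and Lemma \ref{leading} applies.

(2) Use constant cappings, give all generators weight zero, and choose the data in the PSS relations close to $H^0=0$. The same compactness argument shows that a configuration of small energy has no nonconstant spheres and consists of loops close to constant loops. Its class $A$ is then zero. All maps are again $\epsilon$-split, and the leading terms of $\Phi^{\rm FF},\Phi^{\rm PP},\Phi^{\rm MP}$ are invertible. By (V3) the leading term of $\Phi^{\rm PSS}$ is a homotopy equivalence, and Lemma \ref{leading} applies.
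\end{proof}

Join $H$ to a small Morse function by a generic path. Along it the only degeneracies are isolated births and deaths of orbits (see \cite{Lee}), so every Hamiltonian of the path has finitely many $1$-periodic orbits. Cover the path by finitely many of the neighborhoods in Proposition \ref{local}(1). Any two of them which overlap contain a common nondegenerate Hamiltonian. Together with Proposition \ref{local}(2), this proves Theorem \ref{A}(3). \qed

\section{Removing the Novikov Variables---Proof of Theorem \ref{B}}

\subsection{An elementary sieve}

The following standard fact will be used twice. We say that an ideal $\mathfrak a\subset\Z[z_1,\dots,z_\nu]$ is {\bf nonzero at $z$ modulo $\ell$} if one of its elements is.

\begin{lemma}\label{sieve}
Suppose the complex zero set of $\mathfrak a$ has codimension at least two. Let $q\ge1$ and $z^*\in\Z^\nu$. Suppose that for each prime $\ell\nmid q$ the ideal $\mathfrak a$ is nonzero modulo $\ell$ at some integer point. Then there is $z\equiv z^*\pmod q$ at which $\mathfrak a$ is nonzero modulo every prime $\ell\nmid q$.
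\end{lemma}

\begin{proof}
Congruence classes in $\Z^\nu$ are Zariski dense. Choose $z^0\equiv z^*\pmod q$ outside the zero set. It fails at only finitely many primes $\ell\nmid q$. By the Chinese remainder theorem, some congruence class of points $z^1\equiv z^*\pmod q$ works at those primes. The lines joining $z^0$ to the zero set lie in a proper subvariety. So we can choose $z^1$ such that the line $z^0+s(z^1-z^0)$ misses the zero set. The restriction of $\mathfrak a$ to this line contains a nonzero integer $\Delta$, and only primes dividing $\Delta$ can fail on it. At each such prime not dividing $q$, one of $s=0,1$ works. Choose $s$ by the Chinese remainder theorem.
\end{proof}

\subsection{Generators over the Novikov ring}

\begin{prop}\label{descent}
Let $M$ be a finitely presented $R$-module such that $M\otimes_R\Lambda_0$ is generated by $r$ elements. Then $\bar g(M)\le r$. If $\pi$ is finite, then $g(M)\le r$.
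\end{prop}

The first assertion is proved by a truncation argument of a kind familiar from Morse--Novikov theory (compare \cite{Paj}). The last step for the second follows Swan's local-to-global method \cite{Sw65}.

\begin{proof}
{\it Step 1: one variable.} Let $\partial$ be a presentation matrix of $M$. There are matrices $P,B,P'$ over $\Lambda_0$, where $B$ has $r$ columns, with $\partial P+BP'=1$. Truncate them at a high value of $\omega$. Then $\partial P+BP'=1+\Theta$, where $\Theta$ involves finitely many $T^A$, all with $\omega(A)>0$. Approximating $\omega$ by a rational homomorphism and clearing denominators, choose $\xi:\Pi_0\to\Z$ positive on these $A$. After the substitution $T^A\mapsto t^{\xi(A)}$ we have
\begin{equation}\label{matrix}
\partial P+BP'=1+\Theta\quad\text{over }R[t^{\pm1}],\qquad \Theta\text{ has entries in }tR[t].
\end{equation}

{\it Step 2: truncation.} Let $b_1,\dots,b_r\in M[t^{\pm1}]$ be the images of the columns of $B$, and let $v$ bound the absolute values of the exponents in $P'$. Let $x\in M$ and $0\le i<k$. By \eqref{matrix}, $xt^i$ is congruent modulo $t^{i+1}M[t]$ to an $R$-linear combination of the elements $b_lt^u$ with $-v\le u<k+v$. By descending induction on $i$, the projections of these elements generate $\bigoplus_{0\le i<k}Mt^i$. Hence $d(M^{\oplus k})\le r(k+2v)$, and $\bar g(M)\le r$.

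From now on $\pi$ is finite. For any module $M$ and any finite-dimensional representation $\rho$, the definition of $\bar g$ gives
\begin{equation}\label{rho}
\dim(M\otimes_R\rho)\le\bar g(M)\dim\rho .
\end{equation}
Applied to simple $\rho$, this shows that $M\otimes\Q$ and all $M/\ell M$ are generated by $r$ elements. By \eqref{matrix}, $M((t))$ is generated by $r$ elements over $R((t))$.

{\it Step 3: the part of maximal rank.} Let $\varepsilon\in\Q[\pi]$ be the sum of the primitive central idempotents over whose factors $M\otimes\Q$ is free of rank $r$. Put $\bar R=R\varepsilon$, and let $\bar M$ be the image of $M$ in $(M\otimes\Q)\varepsilon$. It is a lattice of the same $\Z$-rank as $\bar R^r$. For each $\ell$, Nakayama's lemma gives a surjection $\bar R^r\otimes\Z_\ell\to\bar M\otimes\Z_\ell$, which is an isomorphism by rank. So $\bar M$ is projective over $\bar R$. Likewise there is an isomorphism $\bar R^r((t))\to\bar M((t))$.

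Let $U$ be the image of $\bar R^r[[t]]$. After multiplying by a power of $t$, we have $t^k\bar M[[t]]\subset U\subset\bar M[[t]]$ for some $k$. As an $\bar R$-module, $U$ is a summand of $\bar M((t))$. Therefore $Y=\bar M[[t]]/U$ is a summand of $\bar M[[t]]/t^k$, and is finitely generated projective. The module $\bar M[[t]]/tU$ has a submodule $U/tU\cong\bar R^r$ with quotient $Y$. It also has a submodule $t\bar M[[t]]/tU\cong Y$ with quotient $\bar M$. Hence $\bar M\oplus Y\cong\bar R^r\oplus Y$, so $\bar M$ is stably free. Replacing $(M,r)$ by $(M\oplus R^s,r+s)$, which does not change $\varepsilon$, we may assume that $\bar M$ is free of rank $r$.

{\it Step 4: lifting a basis.} Let $x\in M^r$ lift a basis of $\bar M$, and let $M'=\ker(M\to\bar M)$. Choose a surjection $y:\Z^\nu\to(M')^r$. Let $\mathfrak a\subset\Z[z]$ be the zeroth Fitting ideal, over $\Z[z]$, of the cokernel of the map $R^r[z]\to M[z]$ given by $x+y(z)$. It is nonzero at $z$ modulo $\ell$ exactly when $x+y(z)$ generates $M/\ell M$.

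Gasch\"utz's lemma \cite{Gas} says that if a finite module is generated by $r$ elements, then every generating $r$-tuple of a quotient lifts to a generating tuple. So such a $z$ exists for each $\ell$. Over $\C$, the modules $\bar M$ and $M'$ have no common simple constituent. The map onto $\bar M\otimes\C$ is always surjective, while the map to $M'\otimes\C$ ranges over all homomorphisms. By the choice of $\varepsilon$, these form a product of spaces of matrices having more columns than rows, in which failure of surjectivity has codimension at least two. Lemma \ref{sieve} with $q=1$ gives $z$ such that $x+y(z)$ generates $M$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

By Theorem \ref{A}, $\CF(H)\oplus E\cong(C\otimes_R\Lambda)\oplus E'$, where $E$ and $E'$ are sums of elementary complexes. Let $t_i$ and $t'_i$ count their summands in degrees $(i+1,i)$ modulo $2N$, and put $u_i=t_i-t_i'$. The degree $i$ part of $\CF(H)$ is free of rank $p_i=p_i(H)$ over $\Lambda_0$. Since $\Lambda_0$ maps to a field, we can compare ranks in degree $i-1$:
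\[
p_{i-1}+u_{i-1}+u_{i-2}=c_{i-1}.
\]
Comparing the cokernels of the differentials into degree $i$ shows that $(M_i\oplus R^{t'_{i-1}})\otimes_R\Lambda_0$ is generated by $p_i+t_{i-1}$ elements. Proposition \ref{descent} gives $\bar g(M_i)\le p_i+u_{i-1}$. Hence
\[
\bar g(M_i)+\bar g(M_{i-1})\le p_i+p_{i-1}+u_{i-1}+u_{i-2}=p_i+c_{i-1}.
\]
The same argument applies to $g$ if $\pi$ is finite, and also if $\Pi_0=0$, since then $\Lambda_0=R$. \qed

\begin{proof}[Proof of Corollary \ref{betti}]
Linear algebra gives
\begin{equation}\label{count}
\dim(M_i\otimes_R\rho)+\dim(M_{i-1}\otimes_R\rho)-c_{i-1}\dim\rho=\sum_{j\equiv i}\dim H_j(X;\rho).
\end{equation}
The first assertion follows from \eqref{rho}, which holds for any $\pi$. Taking $\rho=\F_\ell$ in \eqref{rho} for all $\ell$ gives $\bar g(M_i)\ge\operatorname{rank}(M_i\otimes_R\Z)+\tau_i$. Now apply \eqref{count} with $\rho=\Q$.
\end{proof}

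\section{Stable Morse Functions---Proof of Corollary \ref{stable}}\label{morse}

In this section $M_j$, $c_j$ and $m_j$ refer to the $\Z$-grading of $C$. All complexes, including the elementary ones used in stable isomorphisms, lie in degrees $-1,\dots,2n+1$.

\begin{lemma}\label{cancel}
$C$ is stably isomorphic to a complex $C'$ in which $C'_j$ is stably free of rank $m_j$.
\end{lemma}

\begin{proof}
Consider the following property of the degree $j$: the image of $\partial$ contains a free summand $F_j$ of $C_j$ of rank $c_j-g(M_j)$. It is preserved when elementary complexes are added, and it holds trivially for $j\notin[0,2n]$.

To achieve it for $j\in[0,2n]$, first add elementary complexes in degrees $(j,j-1)$ until there is a surjection $\gamma:R^g\to M_j$ with $g=g(M_j)$. Let $\alpha:C_j\to M_j$ be the projection, and choose $\beta,\eta$ with $\gamma\beta=\alpha$ and $\alpha\eta=\gamma$. Add $g$ elementary complexes in degrees $(j+1,j)$. The new image of $\partial$ is $\ker\alpha\oplus R^g$. It contains the image of $x\mapsto(x-\eta\beta x,\beta x)$, $x\in C_j$. This map has the left inverse $(x,y)\mapsto x+\eta y$, so its image is the required summand.

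Now choose sections $\sigma_j:F_j\to C_{j+1}$ of $\partial$ and retractions $r_j:C_j\to F_j$. On $\sigma_{j-1}F_{j-1}\oplus F_j$ the map $(r_{j-1}\partial,r_j)$ is unitriangular. So these submodules form a degreewise split sum of elementary complexes, which is therefore a direct summand of $C$. Its complement has rank $g(M_j)+g(M_{j-1})-c_{j-1}$ in degree $j$.
\end{proof}

Let $Q(v)=|v_1|^2+|v_2|^2-|v_3|^2-|v_4|^2$ on $\C^4$. The next lemma is the realization theorem of \cite{EG,Dam} with a fixed number of variables; compare \cite{OAI1}.

\begin{lemma}\label{realize}
Let $C'$ be a complex of free $R$-modules stably isomorphic to $C$. Suppose that $GL(C_j')\to\Wh(\pi)$ is onto for some $j$. Then there is a Morse function on $X\times\C^4$, equal to $Q$ outside a compact set, with exactly $\operatorname{rank}C'$ critical points.
\end{lemma}

\begin{proof}
Let $\theta:C\oplus E\to C'\oplus E'$ be an isomorphism, with $E,E'$ sums of elementary complexes. By hypothesis we can choose bases of $C'$ so that the alternating sum of the torsions of the $\theta_j$ vanishes. Enlarge $E$ and $E'$ by the same elementary complexes. An automorphism of those in degrees $(j+1,j)$ moves any prescribed torsion from degree $j$ to degree $j+1$. Proceeding upwards, we make the torsion of every $\theta_j$ vanish. After a further enlargement, each $\theta_j$ is a product of elementary matrices and diagonal matrices with entries in $\pm\pi$.

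Let $f$ be the Morse function defining $C$, and let $\chi$ be a cutoff function on $\C^4$, equal to $1$ near $0$ and supported in $|v|<\frac12$. For small $\epsilon$, the function $Q+\epsilon\chi f$ has Morse complex $C$, shifted by four. We modify it in the cobordism $X\times\{|Q|\le1,\ |v|\le2\}$, keeping it fixed near the boundary. The lower boundary $X\times S^3\times D^4$ has fundamental group $\pi$. All critical points which occur have index and coindex at least three. So every regular level has fundamental group $\pi$, and the handle moves in the proof of the $s$-cobordism theorem are available \cite{Mil}.

Create cancelling pairs to add $E$. Realize $\theta$ by handle slides and by changing lifts and orientations. The based Morse complex is now $C'\oplus E'$. The Whitney trick cancels the pairs making up $E'$.
\end{proof}

We recall a theorem of Bass \cite{Bass}. If a ring is a finite module over a central Noetherian subring of dimension $e$, then its stably free modules of rank at least $e+1$ are free, and $GL_k\to K_1$ is onto for $k\ge e+1$.

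\begin{proof}[Proof of Corollary \ref{stable}]
Here $N=0$, and Theorem \ref{B} gives at least $\sum m_j$ orbits. The hypothesis on $\pi$ is the Eichler condition. By Jacobinski's cancellation theorem \cite{Sw70}, stably free $R$-modules are then free. So the complex $C'$ of Lemma \ref{cancel} is free, and it vanishes outside degrees $0,\dots,2n$.

If $\pi$ is trivial, then $\Wh(\pi)=0$. Otherwise $m_0=1$ and $m_1\ge1$, because $H_0(C')=\Z$ is not free. The rational Morse inequality $m_2-m_1+m_0\ge b_2-b_1+b_0\ge2$ gives $m_2\ge2$, and $GL(C'_2)\to\Wh(\pi)$ is onto by the theorem of Bass. In both cases Lemma \ref{realize} shows that the stable Morse number is at most $\sum m_j$.
\end{proof}

\part{MANIFOLDS WITH FEW FIXED POINTS}

\section*{Outline of Part 2}

We start with a projective surface having fundamental group $G$. Its second homology is large, but almost all of it consists of vanishing cycles. We find one monodromy transformation under which this homology is generated, modulo each prime and apart from a small part, by nine elements. The mapping torus then has small homology with all twisted coefficients, which bounds its stable Morse number.

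\section{Monodromy over the Group Ring}

\subsection{The geometric setup}

In this section $R=\Z[G]$, with the involution $\bar g=g^{-1}$. A {\bf hyperbolic pair} in a lattice is a pair $(e,f)$ with $e\cdot e=f\cdot f=0$ and $e\cdot f=1$.

\begin{situation}\label{sit}
$\tilde Z$ is a smooth three-dimensional complete intersection with a free algebraic action of $G$, and $Z=\tilde Z/G$. $L$ is the Milnor lattice of a singularity $x^{a_1}+y^{a_2}+z^{a_3}$ with pairwise coprime exponents, and contains more than $4|G|+8$ mutually orthogonal hyperbolic pairs. $\mathcal L$ is a very ample line bundle on $Z$ such that $|\mathcal L|$ contains a divisor whose only singular point is of this type, and induces a versal deformation of that point. $S\in|\mathcal L|$ is smooth, with preimage $\tilde S\subset\tilde Z$.
\end{situation}

These data exist. The threefold is given by the Godeaux--Serre construction \cite{Ser}. The lattice $L$ is even and unimodular, and both its indices of inertia tend to infinity with the exponents \cite{Bri}; the classification of indefinite lattices then gives the hyperbolic pairs. For $\mathcal L$ take a high power of an ample bundle, and use finite determinacy and Bertini's theorem.

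By the Lefschetz theorem, $\tilde S$ is simply connected, $\pi_1(S)=\pi_1(Z)=G$, and $H_2(\tilde S)\to H_2(\tilde Z)=\Z$ is onto. Let $V$ be its kernel. It carries the hermitian form
\[
\lambda(x,y)=\sum_{g\in G}(xg\cdot y)\,g,
\]
which is $R$-linear in $y$. Orthogonality will refer to $\lambda$. A loop of smooth divisors in $|\mathcal L|$ lifts to a loop of $G$-invariant divisors in $\tilde Z$, and so acts on $V$ by an $R$-linear isometry. Let $\Gamma$ be the group of these isometries. A {\bf vanishing cycle} is the class in $V$ of a lift of the vanishing sphere along a path to a divisor with one node.

If $\lambda(e,e)=\lambda(e,v)=0$ and $a+\bar a=\lambda(v,v)$, the {\bf Eichler transformation}
\[
\E(e,v,a)(x)=x+e\lambda(v,x)-v\lambda(e,x)-ea\lambda(e,x)
\]
is an isometry. Direct computation gives
\begin{equation}\label{compose}
\E(e,v,a)\,\E(e,w,b)=\E\big(e,v+w,a+b+\lambda(v,w)\big),
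\end{equation}
and $\gamma\E(e,v,a)\gamma^{-1}=\E(\gamma e,\gamma v,a)$ for any isometry $\gamma$.

\begin{lemma}\label{lef}\hfill
\begin{enumerate}
\item The vanishing cycles $\delta$ span $V$ over $\Z$ and satisfy $\lambda(\delta,\delta)=-2$. The reflections $s_\delta(x)=x+\delta\lambda(\delta,x)$ generate $\Gamma$.
\item The vanishing cycles form one $\Gamma$-orbit.
\item $L$ embeds in $V$, with $\lambda$ restricting to its intersection form, and contains a vanishing cycle. For a hyperbolic pair $(e,f)$ in $L$ and $v\in L$ orthogonal to it, $\Gamma$ contains $\E(e,v,v\cdot v/2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) is Lefschetz theory \cite{Lam} for the pullback to $\tilde Z$ of a Lefschetz pencil on $Z$. Each singular member has $|G|$ nodes, and their vanishing spheres are disjoint.

(2) Consider the pairs $(z,D)\in\tilde Z\times|\mathcal L|$ such that $D$ is singular at the image of $z$. They form a projective bundle over the connected variety $\tilde Z$. Hence the Zariski open set where this is the only singular point of $D$, and is a node, is connected. A path in this set, pushed off the discriminant, carries any vanishing cycle to any other up to sign. Finally $s_\delta(\delta)=-\delta$.

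(3) The Milnor fiber embeds in $S$. It is simply connected, so it has $|G|$ disjoint lifts. As $L$ is unimodular, $L\otimes R$ is an orthogonal summand of $V$. By versality, a distinguished basis of $L$ consists of vanishing cycles. Their reflections act on $L\otimes R$ through the monodromy group of the singularity and fix the orthogonal complement. Ebeling \cite{Ebe} proved that, except for the hyperbolic singularities, this group consists of all isometries of $L$ which have real spinor norm one and act trivially on $L^*/L$. The exceptions have positive index one, so they do not occur here. Eichler transformations of $L$ are unipotent and therefore have trivial real spinor norm.
\end{proof}

\subsection{Eichler transformations}

The next proposition adapts to group rings the method of vanishing lattices \cite{Ebe,Bea}.

\begin{prop}\label{eichler}
Let $(e,f)$ be a hyperbolic pair in $L$, let $v\in V$ be orthogonal to $e$ and $f$, and let $a+\bar a=\lambda(v,v)$. Then $\E(e,v,a)\in\Gamma$.
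\end{prop}

\begin{proof}
We first check that the common kernel of any $r=2|G|+4$ linear forms on $L$ contains a hyperbolic pair. Indeed $L$ contains a hyperbolic lattice $P\oplus P^*$ with $\operatorname{rank}P>2r$. The kernel meets $P$ and $P^*$ in primitive sublattices of corank at most $r$. The pairing between these is nonzero modulo every prime, so it takes the value $1$ by Smith normal form. Orthogonality to a vector of $V$ imposes $|G|$ linear conditions on $L$. Thus there is a hyperbolic pair in $L$ orthogonal to any two vectors of $V$ and any two hyperbolic pairs in $L$.

Let $W$ be the set of $w\in V$ such that $\E(e,w,a)\in\Gamma$ for some $a$ and some hyperbolic pair $(e,f)$ in $L$ orthogonal to $w$. We claim that any such pair can then be used. Suppose $(e',f')$ is orthogonal to $e$, $f$ and $w$. The elements $\E(e,f',0)$ and $\E(f,e',0)$ of $\Gamma$ fix $w$ and act on $\Z e+\Z e'$ by generators of $SL_2(\Z)$. Conjugation by a suitable product of them takes $\E(e,w,a)$ to $\E(e',w,a)$. For any two pairs orthogonal to $w$ there is a third orthogonal to both and to $w$, so the claim follows.

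Using a pair orthogonal to two given vectors, \eqref{compose} now shows that $W$ is a subgroup. Using a pair orthogonal to $w$ and a vanishing cycle $\delta$, we obtain
\[
s_\delta\,\E(e,w,a)\,s_\delta^{-1}=\E(e,s_\delta w,a).
\]
So $W$ is $\Gamma$-invariant. It contains a vanishing cycle by Lemma \ref{lef}(3). Hence $W=V$ by Lemma \ref{lef}(1) and (2).

Two admissible values of $a$ differ by an element $c$ with $c+\bar c=0$. In $\Z[G]$ this implies $c=x-\bar x$ for some $x$. Take a hyperbolic pair $(u,u')$ in $L$ orthogonal to $(e,f)$. By \eqref{compose}, the commutator of elements $\E(e,u,\cdot)$ and $\E(e,u'x,\cdot)$ of $\Gamma$ is $\E(e,0,x-\bar x)$. So every admissible $a$ occurs.
\end{proof}

\subsection{One monodromy transformation for all primes}

Fix a hyperbolic pair $(e,f)$ in $L$, and let $V'$ be its orthogonal complement in $V$. A {\bf word} is a product of transformations $\E(e,v,a)$ and $\E(f,v,a)$ with $v\in V'$. Words lie in $\Gamma$ by Proposition \ref{eichler}.

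For a prime $\ell$, let $\mathfrak j\subset R$ be the preimage of the Jacobson radical of $\F_\ell[G]$. Let $V_\ell$ be the quotient of $V/V\mathfrak j$ by the radical of the $R/\mathfrak j$-valued form $\lambda$.

\begin{lemma}\label{oneprime}
For each $\ell$ there is a word $\gamma_\ell$ such that $V_\ell$ is generated by six elements over $R[\gamma_\ell]$.
\end{lemma}

\begin{proof}
Since $V$ is spanned by vanishing cycles, each $\lambda(v,v)$ has the form $a+\bar a$. The class $\mu(v)$ of $a$ modulo $\{x-\bar x\}$ is well defined. It satisfies
\[
\mu(v+w)=\mu(v)+\mu(w)+\lambda(v,w),\qquad \mu(vx)=\bar x\mu(v)x .
\]
So $(\lambda,\mu)$ descends to a quadratic module structure on $V'/V'\mathfrak j$.

Write $R/\mathfrak j$ as a product of minimal involution-invariant ideals $\mathsf A$. Each is a matrix ring over a finite field, or a product of two such rings exchanged by the involution. Choose a complement to the radical of $\lambda$ in $V'\otimes_R\mathsf A$; it is a nonsingular quadratic module. We use Morita theory and Witt decomposition \cite[Chapters I, II]{Knus}. In the first case the complement corresponds to a quadratic, symplectic or hermitian space over a finite field, whose anisotropic part has dimension at most two. In the second case it is hyperbolic. In both cases it is the orthogonal sum of a module generated by four elements and free hyperbolic planes with bases $(e_j,f_j)$, $1\le j\le s$, where $\mu(e_j)=\mu(f_j)=0$. Let $e_0,f_0$ be the $\mathsf A$-components of $e,f$.

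Lift $f_j$ to $v\in V'$ with zero components in the other factors. Then $\mu(v)$ vanishes modulo $\mathfrak j$, so there is an admissible $a\in\mathfrak j$. The transformation $\E(e,v,a)$ is the identity on the other factors. On the $\mathsf A$-factor it sends $e_j\mapsto e_j+e_0$ and $f_0\mapsto f_0-f_j$. In the same way, a transformation $\E(f,v,a)$ with $v$ lifting $e_j$ sends $e_0\mapsto e_0-e_j$ and $f_j\mapsto f_j+f_0$. Both fix the remaining basis vectors and the complement of the planes.

A product of three of these transformations exchanges the planes $0$ and $j$ up to sign. So some word permutes the planes $0,\dots,s$ cyclically up to sign and acts trivially on the other factors. Under it, the $\mathsf A$-factor of $V_\ell$ is generated by $e_0$, $f_0$ and four more elements. Multiply these words over all $\mathsf A$, and add the corresponding generators.
\end{proof}

\begin{prop}\label{allprimes}
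There is $\gamma\in\Gamma$ such that, for every prime $\ell$, the module $V_\ell\otimes\overline\F_\ell$ is generated by nine elements over $\overline\F_\ell[G][\gamma]$.
\end{prop}

\begin{proof}
If $\ell\nmid|G|$, then $\mathfrak j=\ell R$, and $V/\ell V$ is a hyperplane in the nondegenerate space $H_2(\tilde S;\F_\ell)$. Its radical has dimension at most one. So $V/\ell V$ is generated by seven elements over $R[\gamma_\ell]$.

Fix $\ell_0\nmid|G|$. Lifts of seven generators of $V/\ell_0V$ generate a subgroup of finite index in $V$ under $R[\gamma_{\ell_0}]$. They therefore generate $V/\ell V$ for all $\ell$ outside a finite set $\Sigma$, which we take to contain the prime divisors of $|G|$. Concatenate $\gamma_{\ell_0}$ and the words $\gamma_\ell$, $\ell\in\Sigma$. Let $\E(u_j,v_j,a_j)$, $1\le j\le\nu$, be the letters of the result, where $u_j\in\{e,f\}$. Define
\[
\gamma(z)=\prod_{j=1}^\nu\E(u_j,v_jz_j,a_jz_j^2).
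\]
This is polynomial in $z$ and lies in $\Gamma$ for $z\in\Z^\nu$. Each of the concatenated words is the value of $\gamma(z)$ at a point of $\{0,1\}^\nu$.

For $x\in V^7$, consider the matrix, in a $\Z$-basis of $V$, whose columns are the vectors $\gamma(z)^ix_kg$ with $0\le i<\operatorname{rank}_\Z V$, $1\le k\le7$ and $g\in G$. Let $\mathfrak b\subset\Z[z]$ be generated by the maximal minors of all these matrices. By the preceding paragraphs, for each $\ell\nmid|G|$ the ideal $\mathfrak b$ is nonzero modulo $\ell$ at some integer point.

Expand each element of $\mathfrak b$ as a polynomial in one variable $z_j$, for each $j$ in turn. Let $\mathfrak a\supset\mathfrak b$ be generated by all coefficients so obtained. An irreducible polynomial dividing the nonzero $z_j$-coefficients of a nonzero polynomial does not involve $z_j$. Hence the complex zero set of $\mathfrak a$ contains no hypersurface.

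Choose $z^*$ with $\gamma(z^*)\equiv\gamma_\ell\pmod\ell$ for all $\ell\mid|G|$. Apply Lemma \ref{sieve} to $\mathfrak a$ with $q=|G|$, and let $\gamma=\gamma(z)$ for the resulting point $z$. For $\ell\mid|G|$ the conclusion holds by Lemma \ref{oneprime}.

For $\ell\nmid|G|$, some element of $\mathfrak b$ does not vanish identically on a coordinate line through $z$ in $\overline\F_\ell^{\,\nu}$. So there is $z'\in\overline\F_\ell^{\,\nu}$, differing from $z$ in only one coordinate $j$, such that seven elements generate $V\otimes\overline\F_\ell$ under $G$ and $\gamma(z')$. The image of $\gamma(z')-\gamma(z)$ lies in the submodule generated by two elements, namely the images of $u_j$ and $v_j$ under the first $j-1$ factors of $\gamma(z)$. The submodule generated by all nine elements under $G$ and $\gamma(z)$ is thus invariant under $\gamma(z')$. It is therefore all of $V\otimes\overline\F_\ell$.
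\end{proof}

\section{The Mapping Torus---Proof of Theorem \ref{C}}

\subsection{A symplectic manifold with small twisted homology}

In Situation \ref{sit}, choose a smooth loop $S_s$ of smooth divisors whose monodromy is the element $\gamma$ of Proposition \ref{allprimes}. Define
\[
X=\{(x,s,t)\in Z\times S^1\times S^1\mid x\in S_s\}.
\]
Let $\omega_Z$ be a K\"ahler form on $Z$. On $X$ the form $\omega_Z^3$ vanishes, since it is pulled back from a $5$-manifold. Hence
\[
(\omega_Z+ds\wedge dt)^3=3\,\omega_Z^2\wedge ds\wedge dt\ne0,
\]
and $X$ is a closed symplectic $6$-manifold. Comparing the fibrations of $X$ and $Z\times T^2$ over $T^2$ gives $\pi=\pi_1(X)=G\times\Z^2$. Write $h=h(G)$ and $B=52+8h$.

\begin{lemma}\label{small}
For every simple $\overline\F_\ell[\pi]$-module $\rho$, one has $\sum_j\dim H_j(X;\rho)\le B\dim\rho$.
\end{lemma}

\begin{proof}
Put $\kk=\overline\F_\ell$. Such a module is a simple $\kk G$-module, also denoted by $\rho$, on which $\Z^2$ acts by scalars. By the Wang sequence and the K\"unneth formula, for some $\tau\in\kk^*$,
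\begin{equation}\label{wang}
\sum_j\dim H_j(X;\rho)\le4\sum_j\dim\coker\big(1-\tau\gamma:H_j(S;\rho)\to H_j(S;\rho)\big).
\end{equation}
By Poincar\'e duality, the groups with $j\ne2$ have total dimension at most
\[
2\dim\rho+\dim H_1(G;\rho)+\dim H_1(G;\rho^*).
\]

Let $I(\rho)$ be the image of $V\otimes_{\Z G}\rho$ in $H_2(S;\rho)$. The sequence
\[
H_2(\tilde S)\otimes_{\Z G}\rho\to H_2(S;\rho)\to H_2(G;\rho)\to0
\]
is exact, and $H_2(\tilde S)/V\cong\Z$. So $I(\rho)$ has codimension at most $\dim\rho+\dim H_2(G;\rho)$.

Let $K\subset I(\rho)$ be the image of the tensor product of $\rho$ with the radical of $\lambda$ on $V/V\mathfrak j$. The intersection pairing between $H_2(S;\rho^*)$ and $H_2(S;\rho)$ is perfect. On classes coming from $V$ it is
\[
(x\otimes\xi,\,y\otimes\eta)\mapsto\langle\xi,\lambda(x,y)\eta\rangle .
\]
As $\mathfrak j$ annihilates $\rho$, the space $K$ is orthogonal to $I(\rho^*)$. Hence $\dim K\le\dim\rho+\dim H_2(G;\rho^*)$.

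Both $K$ and $I(\rho)$ are $\gamma$-invariant, and $I(\rho)/K$ is a quotient of $V_\ell\otimes_{\Z G}\rho$. By Proposition \ref{allprimes}, the cokernel of $1-\tau\gamma$ on this quotient has dimension at most $9\dim\rho$. Adding the contributions, the sum on the right of \eqref{wang} is at most $(13+2h)\dim\rho$.
\end{proof}

\begin{prop}\label{function}
There is a Morse function on $X\times\C^4$, equal to $Q$ outside a compact set, with at most $112h+834$ critical points.
\end{prop}

\begin{proof}
We use the notation of Section \ref{morse}. The ring $\Z[\pi]$ is finite over its central subring $\Z[\Z^2]$, which is Noetherian of dimension three. By the Forster--Swan theorem \cite{Sw67}, a finitely generated $\Z[\pi]$-module is generated by $r+3$ elements if it is generated by $r$ elements locally at every maximal ideal of this subring. The residue fields are finite. So by Nakayama's lemma the local condition for a module $M$ says that $\dim(M\otimes\rho)\le r\dim\rho$ for all $\rho$ as in Lemma \ref{small}.

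Put $e_j=c_{j-1}-c_{j-2}+\cdots$. Then
\[
\dim(M_j\otimes\rho)=e_j\dim\rho+\sum_{i\le j}(-1)^{j-i}\dim H_i(X;\rho)\le(e_j+B)\dim\rho .
\]
Hence $g(M_j)\le e_j+B+3$. Since $e_j+e_{j-1}=c_{j-1}$, we obtain $m_j\le2B+6$ for $0\le j\le6$. Also $m_{-1}=m_7=0$.

To the complex of Lemma \ref{cancel}, add four elementary complexes in each of the eight pairs of adjacent degrees in $[-1,7]$. Every term now has rank at least four. By the theorem of Bass, the terms are free and their automorphism groups map onto $\Wh(\pi)$. The total rank is at most $7(2B+6)+64=112h+834$. Apply Lemma \ref{realize}.
\end{proof}

\subsection{From Morse functions to Hamiltonian diffeomorphisms}

The following construction is taken from \cite{OAI1}. We include a short proof.

\begin{lemma}\label{insert}
Let $X$ be a closed symplectic manifold. Let $F$ be a Morse function on $X\times\C^4$ with $k$ critical points, equal to $Q$ outside a compact set. Then $X\times(S^2)^4$ has a nondegenerate Hamiltonian diffeomorphism with exactly $16k$ fixed points.
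\end{lemma}

\begin{proof}
Let $\theta:S^2\to[0,1]$ generate the rotation of period one. In Darboux coordinates at the two poles, $\theta$ and $1-\theta$ respectively equal $c|v|^2$ for a constant $c>0$. For small $\eta>0$, choose $\kappa$ with $0<\kappa'<1$, with $\kappa'=\eta$ on $[0,\frac13]$ and $\kappa'=1-\eta$ on $[\frac23,1]$. The time-one map $\psi_0$ of $\kappa(\theta)$ fixes only the poles. Near each of them it is the time-one map of $\eta c|v|^2$.

Thus $\psi=\psi_0\times\psi_0\times\psi_0^{-1}\times\psi_0^{-1}$ has sixteen fixed points. On a ball $U$ around each of them, of radius independent of $\eta$, it is the time-one map of $\eta cQ$. Replacing $F(x,v)$ by $r^2F(x,v/r)$ for small $r$, we may assume that $F=Q$ outside $X\times\frac12U$.

The flow of $Q$ preserves $|v|$. Hence $\phi^{-t}_{\eta cQ}\circ\phi^t_{\eta cF}$ is a Hamiltonian isotopy with compact support in $X\times U$. Precompose $\mathrm{id}_X\times\psi$ with its time-one map in each of the sixteen regions. The resulting Hamiltonian diffeomorphism has no fixed point outside these regions, and equals $\phi^1_{\eta cF}$ in each of them. A Lipschitz vector field has no nonconstant orbits of small period \cite{Yor}. So for small $\eta$ the fixed points of $\phi^1_{\eta cF}$ are the critical points of $F$. They are nondegenerate because $F$ is Morse.
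\end{proof}

\subsection{Proofs of Theorem \ref{C} and Corollary \ref{arnold}}

Proposition \ref{function} and Lemma \ref{insert} give a nondegenerate Hamiltonian diffeomorphism of the $14$-manifold $X\times(S^2)^4$ with at most $16(112h+834)$ fixed points. This proves Theorem \ref{C}(2).

For (1), let $Y$ be a closed connected symplectic manifold with fundamental group $G\times\Z^2$, and pull back a simple $\overline\F_\ell G$-module $\rho$ to this group. Since $G$ is a retract of $\pi_1(Y)$, the map $H_j(Y;\rho)\to H_j(G;\rho)$ is onto for $j\le2$. Corollary \ref{betti} gives the lower bound. \qed

\begin{proof}[Proof of Corollary \ref{arnold}]
Let $G_k=SL_2(\F_5)^k$. The group $SL_2(\F_5)$ has order $120$, and its first and second integral homology groups vanish. A simple $\overline\F_\ell G_k$-module is a tensor product of $k$ simple modules. A trivial factor has no homology in degrees $1$ and $2$. A nontrivial factor has none in degree $0$. By the K\"unneth formula, $H_1$ and $H_2$ vanish unless at most two factors are nontrivial, and in that case they agree with the corresponding groups for $G_2$. Hence $h(G_k)\le h(G_2)$ for all $k$.

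On the other hand, the $k$ projections are distinct homomorphisms from $G_k\times\Z^2$ to $SL_2(\F_5)$. If $G_k\times\Z^2$ has $d$ generators, it follows that $120^d\ge k$. Apply Theorem \ref{C}(2) to $G_k$.
\end{proof}

\end{document}
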